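\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conventions}[theorem]{Conventions}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\alph{enumi})}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\G}{\mathrm{G}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\hook}{\lrcorner\,}
\renewcommand{\Re}{\mathrm{Re}\,}
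\renewcommand{\Im}{\mathrm{Im}\,}

\begin{document}
\title{Complete $\Spin(7)$- and $\G_2$-manifolds\\ of infinite topological type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Hitchin flow produces metrics with holonomy in $\Spin(7)$ from cocalibrated $\G_2$-structures, but these metrics are rarely complete. We construct complete, simply connected Riemannian manifolds with holonomy equal to $\Spin(7)$, and with holonomy equal to $\G_2$, whose second Betti number is infinite. Their volume growth is $r^\nu$, where $\nu$ is any real number in $[6,8)$ in the first case and in $[3,4)$ in the second. The main tool is a version of Joyce's existence theorem for non-compact manifolds which assumes nothing about the ends except bounded geometry.
\end{abstract}

\section{Introduction}

A $\Spin(7)$-structure on an eight-dimensional manifold $M$ is a four-form $\Phi$ that is linearly equivalent to the Cayley form at each point. It determines a Riemannian metric and an orientation. It is parallel for this metric exactly when
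\begin{equation*}
d\Phi=0,
\end{equation*}
and is then called \emph{torsion-free}. In that case the metric is Ricci-flat and its holonomy lies in $\Spin(7)$. The seven-dimensional counterpart is a $\G_2$-structure $\varphi$, which is torsion-free if $\varphi$ and $\star\varphi$ are both closed, and \emph{cocalibrated} if $\star\varphi$ is closed.

Real-analytic cocalibrated $\G_2$-structures are the initial values from which the Hitchin flow \cite{Hi} builds torsion-free $\Spin(7)$-structures. This motivates Freibert's classification \cite{Fr} of the products of four- and three-dimensional Lie groups that carry a left-invariant one. If completeness is not required, there are many solutions: Crowley and Nordstr\"om \cite{CN} showed that $N\times(-\epsilon,\epsilon)$ has a torsion-free $\Spin(7)$-structure for every closed spin seven-manifold $N$. Completeness is much more restrictive. For large classes of solvable groups, the left-invariant flow can be completed only if it is flat \cite{BCFG}.

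One therefore wants to know how complicated a complete manifold with exceptional holonomy can be. The first examples are due to Bryant and Salamon \cite{BS}. Further ones come from cohomogeneity one methods \cite{CGLP,Le}, from resolutions of orbifolds with quasi-ALE or cylindrical ends \cite{J2,KN,Ko}, and from torus bundles over asymptotically conical spaces \cite{FHN1,Fo,Ca}; see also \cite{FHN2}. To the best of our knowledge, all previous examples with holonomy equal to $\G_2$ or $\Spin(7)$ have finite topological type and an integer order of volume growth. The situation is different in hyperk\"ahler geometry. Anderson, Kronheimer and LeBrun \cite{AKL} found complete four-dimensional examples with $b_2=\infty$, Hattori \cite{Ha} realised every order of growth in $(3,4)$ among these, and there are analogues in higher dimensions \cite{Go,DS}.

We show that both phenomena occur for both exceptional holonomy groups.

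\begin{theorem}\label{th:main}
Let $\nu$ be a real number.
\begin{enumerate}
\item If $3\le \nu<4$, there is a complete, simply connected Riemannian seven-manifold with holonomy equal to $\G_2$, with $b_2=\infty$ and with volume growth $r^\nu$.
\item If $6\le \nu<8$, there is a complete, simply connected Riemannian eight-manifold with holonomy equal to $\Spin(7)$, with $b_2=\infty$ and with volume growth $r^\nu$.
\end{enumerate}
All these manifolds have bounded curvature and positive injectivity radius.
\end{theorem}

The proof has an analytic and a geometric part. Gluing constructions on non-compact manifolds usually rest on Fredholm theory for a fixed asymptotic model, and no such theory is at hand for ends of infinite type. Proposition \ref{pro:existence} avoids it. It says that a $\Spin(7)$-structure of bounded geometry which is close to a closed four-form, in $L^2$ and in a H\"older norm, is close to a torsion-free one. The idea of combining a global $L^2$-estimate for an anti-self-dual form with local elliptic estimates is due to Joyce \cite[Chapter 13]{J2}, who uses it on compact manifolds. We implement it with an operator of order zero, the analogue of the Beurling transform used in \cite{DoS}. Its $L^2$-norm is at most one on every manifold, so no Laplacian has to be inverted.

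The geometric part is to find orbifolds of infinite type whose singular set is compact and can be resolved, in such a way that the resolution is simply connected. For $\G_2$ we divide the product of a four-dimensional hyperk\"ahler manifold and a three-torus by the tetrahedral group. For $\Spin(7)$ we divide a hyperk\"ahler quotient of three such four-manifolds by $\bZ_2^2$. The local models in the latter case, and the device of killing the fundamental group by resolving with respect to two different complex structures, are taken from \cite{J1}.

Section \ref{sec:prelim} collects the linear algebra, the local models and the facts about four-dimensional hyperk\"ahler manifolds that we need. Subsection \ref{subsec:existence} contains the existence theorem, and Subsection \ref{subsec:resolution} applies it to orbifolds. The two parts of Theorem \ref{th:main} are proved in Subsections \ref{subsec:G2} and \ref{subsec:Spin7}.

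\section{Preliminaries}\label{sec:prelim}

\begin{conventions}
Manifolds and orbifolds are connected, and cohomology has real coefficients. The smooth part of an orbifold $Z$ is $Z^{\reg}$. The letter $C$ denotes positive constants which may change from line to line, and $f\asymp h$ means $C^{-1}h\le f\le Ch$. A space has \emph{volume growth $r^\nu$} if $\vol\, B(p,r)\asymp r^\nu$ for $r\ge1$ and some fixed $p$. This property survives bi-Lipschitz changes of the metric, modifications of a compact subset, finite quotients and products with compact manifolds.
\end{conventions}

\subsection{$\Spin(7)$- and $\G_2$-structures on vector spaces}

Let $\omega_0$ and $\Omega_0$ be the standard K\"ahler form and complex volume form on $\bC^n$. The Cayley form on $\bR^8=\bC^4$ and the standard $\G_2$-structure on $\bR\oplus\bC^3$ are
\begin{equation}\label{eq:standard}
\Phi_0=\tfrac12\omega_0^2+\Re\Omega_0,\qquad
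\varphi_0=d\vartheta\wedge\omega_0+\Re\Omega_0,\qquad
\star\varphi_0=\tfrac12\omega_0^2-d\vartheta\wedge\Im\Omega_0 .
\end{equation}
The form $ds\wedge\varphi_0+\star\varphi_0$ on $\bR\oplus\bR^7$ is equivalent to $\Phi_0$. We write $\mathcal A$ for the $\mathrm{GL}(8,\bR)$-orbit of $\Phi_0$ and $\Lambda^4_\pm$ for the spaces of self-dual and anti-self-dual four-forms. The components of a four-form $e$ are $e^\pm$.

\begin{lemma}\label{le:graph}
On a ball around $0\in\Lambda^4_-$ there is a smooth $\Spin(7)$-equivariant map $F$ with values in $\Lambda^4_+$ such that $F(0)=0$, $dF_0=0$ and $\Phi_0+a+F(a)\in\mathcal A$ for all $a$.
\end{lemma}
\begin{proof}
The map $h\mapsto\exp(h)^*\Phi_0-\Phi_0$ on trace-free symmetric endomorphisms is equivariant. Its derivative at $0$ is an isomorphism onto $\Lambda^4_-$, see \cite[Section 10.5]{J2}. So its image is, near $0$, a graph over $\Lambda^4_-$ which is tangent to $\Lambda^4_-$.
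\end{proof}

Let $V=V'\oplus V''$ be the sum of two four-dimensional hyperk\"ahler vector spaces. Denote its complex structures by $I_m=(I_m',I_m'')$ and its K\"ahler forms by $\omega_m=\omega_m'+\omega_m''$, $m=1,2,3$. The group $Q=\{\pm1,\pm I_1,\pm I_2,\pm I_3\}$ acts freely on $V\setminus\{0\}$ and preserves
\begin{equation}\label{eq:hk}
\Phi=\tfrac12\left(\omega_1^2+\omega_2^2-\omega_3^2\right).
\end{equation}

\begin{lemma}\label{le:twoSU4}
The form \eqref{eq:hk} equals $\frac12\omega^2+\Re\Omega$ for an $\SU(4)$-structure with complex structure $I_1$, and also for one with complex structure $(I_3',-I_3'')$.
\end{lemma}
\begin{proof}
We have $\Phi=\vol'+\vol''+\omega_1'\wedge\omega_1''+\omega_2'\wedge\omega_2''-\omega_3'\wedge\omega_3''$. In the first case take $\omega=\omega_1$ and $\Omega=(\omega_2'+i\omega_3')\wedge(\omega_2''+i\omega_3'')$. In the second case take $\omega=\omega_3'-\omega_3''$ and $\Omega=(\omega_1'+i\omega_2')\wedge(\omega_1''-i\omega_2'')$.
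\end{proof}

\subsection{Torsion-free structures on manifolds and orbifolds}\label{subsec:mfds}

If a simply connected manifold has a torsion-free $\G_2$-structure, its holonomy group is $\{1\}$, $\SU(2)$, $\SU(3)$ or $\G_2$. For a torsion-free $\Spin(7)$-structure the further possibilities are $\SU(2)\times\SU(2)$, $\Sp(2)$, $\SU(4)$ and $\Spin(7)$, see \cite[Sections 10.2 and 10.5]{J2}. This gives the following criterion.

\begin{lemma}\label{le:holonomy}
A simply connected manifold with a torsion-free $\G_2$-structure has holonomy $\G_2$ if it has no non-zero parallel one-form. A simply connected manifold with a torsion-free $\Spin(7)$-structure has holonomy $\Spin(7)$ if it has no non-zero parallel one-form or two-form.
\end{lemma}

\begin{definition}
Let $A\ge1$. A $\G_2$- or $\Spin(7)$-structure with metric $g$ is \emph{$A$-bounded at $p$} if $p$ is the centre of a chart onto a Euclidean ball of radius $1/A$ in which $A^{-1}\delta\le g\le A\delta$ and the defining form has $C^4$-norm at most $A$. It is \emph{$A$-bounded} if this holds at every point. In that case $g$ is complete, and for a differential form $e$ we put
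\begin{equation*}
\|e\|:=\|e\|_{L^2}+\|e\|_{C^{2,1/2}}.
\end{equation*}
The H\"older norm is the supremum of the norms in such charts, taken on the balls of half the radius.
\end{definition}

\begin{definition}
A Ricci-flat orbifold is \emph{tame} if it is complete, its curvature is bounded and $\inf_p\vol\, B(p,r)>0$ for every $r>0$.
\end{definition}

Products and finite quotients of tame orbifolds are tame. On a tame orbifold, the injectivity radius has a positive lower bound at the points of distance at least $\epsilon>0$ from the singular set \cite[Section 4]{CGT}. Harmonic coordinates \cite{JK} and the equation $\mathrm{Ric}=0$ then give charts of uniform size in which all derivatives of the metric are bounded. So a torsion-free structure on a tame orbifold is $A$-bounded at all these points, for some $A$ depending on $\epsilon$.

\subsection{The local models}\label{subsec:models}

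For $n=3,4$, let $\bZ_n$ act on $\bC^n$ by scalars and let $X_n$ be the blow-up of $\bC^n/\bZ_n$ at the origin. It is the canonical bundle of $\bC P^{n-1}$ and so is simply connected. Calabi \cite{Cal} found a complete Ricci-flat K\"ahler metric on $X_n$ with holonomy $\SU(n)$, see also \cite[Section 8.2]{J2}. Away from the exceptional divisor its complex volume form is $\Omega_0$ and its K\"ahler form is $\omega_0+dd^cu$. Here $u$ depends only on the radius $r$, and $\nabla^ku=O(r^{2-2n-k})$ as $r\to\infty$.

The formulas \eqref{eq:standard} now define a torsion-free $\Spin(7)$-structure $\Phi$ on $X_4$ and a torsion-free $\G_2$-structure $\varphi$ on $S^1\times X_3$. If $\sigma$ is one of the forms $\Phi$, $\varphi$, $\star\varphi$ and $\sigma_0$ is its flat version, then for $r\ge1$
\begin{equation}\label{eq:ALE}
\sigma=\sigma_0+d\eta,\qquad |\nabla^k\eta|\le C_k\,r^{1-2n-k}.
\end{equation}
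Indeed, one may take $\eta=-d\vartheta\wedge d^cu$ for $\varphi$, and $\eta=d^cu\wedge(\omega_0+\frac12dd^cu)$ for the four-forms.

The third model is from \cite{J1}. By Lemma \ref{le:twoSU4}, we may regard $X_4$ as the blow-up of $V/\langle I_1\rangle$ with respect to $I_1$. The map $I_2$ induces an antiholomorphic involution of $X_4$ which preserves $\Phi$ and $\eta$ and reverses the K\"ahler form. It has no fixed point on $\bC P^3$, because $I_2^2=-1$, and none elsewhere, because $Q$ acts freely on $V\setminus\{0\}$. We call the quotient $X_Q$. It is asymptotic to $V/Q$, and the homomorphism from the fundamental group $Q$ of its end to $\pi_1(X_Q)=\bZ_2$ is onto, with kernel $\langle I_1\rangle$.

\begin{lemma}\label{le:models}
On $X_Q$ there is no non-zero parallel one-form or two-form. The parallel one-forms on $\bR\times X_3$ are the multiples of $d\vartheta$.
\end{lemma}
\begin{proof}
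For $n\ge3$, the group $\SU(n)$ fixes no non-zero one-form on $\bC^n$, and it fixes only those two-forms which are multiples of $\omega_0$. The K\"ahler form of $X_4$ does not descend to $X_Q$.
\end{proof}

\subsection{Four-dimensional hyperk\"ahler manifolds}\label{subsec:GH}

Let $c\ge0$ and let $P\subset\bR^3$ be a non-empty set with $\sum_{\lambda\in P}(1+|\lambda|)^{-1}<\infty$. Put
\begin{equation*}
V(x)=c+\sum_{\lambda\in P}\frac1{2|x-\lambda|}.
\end{equation*}
The Gibbons--Hawking construction \cite{AKL} gives a complete hyperk\"ahler four-manifold $Y=Y(P,c)$ with a $\U(1)$-action and quotient map $x\colon Y\to\bR^3$. Over $\bR^3\setminus P$ this is a principal bundle with a connection $\theta$ such that $d\theta=-\star dV$, and
\begin{equation*}
g=V|dx|^2+V^{-1}\theta^2,\qquad \omega_m=\theta\wedge dx^m+V\star dx^m .
\end{equation*}
Here $\star$ is the Euclidean Hodge star. The generator $\xi$ of the action has length $V^{-1/2}$ and hyperk\"ahler moment map $x$. Over each point of $P$ lies one fixed point, called a \emph{nut}, near which $x$ is the Hopf map $\bC^2\to\bR^3$. The volume measure of $Y$ projects to $2\pi V\,dx$.

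A rotation of $\bR^3$ which preserves $P$ lifts to an automorphism of the bundle which preserves $\theta$, since $\bR^3\setminus P$ is simply connected. The lift extends to an isometry of $Y$, and it transforms the $\omega_m$ in the same way as the $dx^m$. It is unique up to $\U(1)$. Over each component of the complement of $P$ in the axis of rotation, it acts as a constant element of $\U(1)$. If $0\notin P$, we call the lift which is the identity over $0$ the \emph{standard lift}. The standard lifts of a group of rotations form an action of that group.

We write $\rho(x)$ for the distance from $x$ to $P$. We call $(P,c)$ \emph{regular} if distinct points of $P$ have distance at least one and $V-1/(2\rho)$ is bounded.

\begin{lemma}\label{le:GHtame}
Let $(P,c)$ be regular. Then:
\begin{enumerate}
\item $Y$ is tame and $|\nabla\xi|$ is bounded.
\item There is $r_0>0$ such that each orbit meets each ball of radius $r_0$ in a set of length at most one.
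\end{enumerate}
\end{lemma}
\begin{proof}
The function $V$ is positive and harmonic on the ball of radius $\rho(x)$ around $x$. So its Euclidean gradient satisfies $|dV|\le3V/\rho$. Since $V\rho\ge\frac12$, we get $|d(V^{-1}\theta)|_g\le CV^{-2}|dV|\le C$. This bounds $\nabla\xi$. For the other claims we give two families of charts.

Near $\lambda\in P$ write $V=1/(2|x-\lambda|)+h$. On $\{|x-\lambda|<\frac12\}$, the function $h\ge0$ is harmonic and has a bound independent of $\lambda$. In the coordinates $q\in\bC^2$ of the Hopf map,
\begin{equation*}
\omega_m=\omega_m^{\mathrm{flat}}+B\wedge dx^m+h\star dx^m,\qquad dB=-\star dh,
\end{equation*}
and the volume form is $1+h|q|^2$ times the flat one. We choose for $B$ the radial primitive. Then, over $\{|x-\lambda|\le\frac13\}$, these metrics lie in a $C^\infty$-compact family, and the orbits are round circles. This proves the claims near all points with $\rho\le\frac14$.

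Now let $\rho(x_0)\ge\frac14$ and $v=V(x_0)$, so that $1/(2\rho(x_0))\le v\le C$. Put $y=\sqrt v\,(x-x_0)$ and $w=V/v$. Then $w(0)=1$, and $w$ is positive and harmonic for $|y|<\frac13$, because $\sqrt v\,\rho(x_0)\ge\sqrt{\rho(x_0)/2}>\frac13$. So $w$ and $1/w$ are uniformly bounded, with all derivatives, for $|y|\le\frac14$. Over this ball
\begin{equation*}
g=w|dy|^2+w^{-1}(ds+B)^2,\qquad dB=-\star dw,
\end{equation*}
where $B$ is again uniformly bounded with all derivatives. The orbits are the $s$-circles, and $s$ has period $2\pi/\sqrt v\ge C^{-1}$. This proves the claims near the remaining points.
\end{proof}

The next lemma is an equivariant form of the examples in \cite{Ha}.

\begin{lemma}\label{le:growth}
Let $H\subset\SO(3)$ be finite. Let $P_0\subset\bR^3\setminus\{0\}$ be a finite, possibly empty, $H$-invariant set whose points have mutual distance at least one. Let $\alpha\in[3,4)$ and $\beta=\frac{2\alpha-6}{\alpha-2}\in[0,1)$. Then there is a regular pair $(P,c)$ with $P\supset P_0$ such that:
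\begin{enumerate}
\item $P$ is infinite and $H$-invariant. The points of $P\setminus P_0$ have norm at least two and lie on no axis of $H$.
\item $V\ge C^{-1}(1+|x|)^{-\beta}$ everywhere, $V\le C(1+|x|)^{-\beta}$ on a non-empty open cone $\mathcal C$, and $\int_{|x|\le R}V\,dx\le CR^{3-\beta}$ for $R\ge1$.
\item $Y(P,c)$ has volume growth $r^\alpha$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $\beta>0$, put $c=0$ and $\gamma=1/(1-\beta)$. If $\beta=0$, put $c=1$ and $\gamma=2$. Choose a vector $v$ on no axis of $H$, and let $P$ be the union of $P_0$ and the $H$-orbits of the points $n^\gamma v$, $n\ge1$. If $v$ is long enough, then (a) holds and the points of $P$ have mutual distance at least one.

Suppose that $n^\gamma v$ is the point nearest to $x$ on its ray. Then $|x-k^\gamma v|\ge\frac12|k^\gamma-n^\gamma||v|\ge\frac12|k-n|^\gamma|v|$ for all $k$. Since $\gamma>1$, the points other than the nearest one on each ray contribute a bounded amount to $V(x)$. There is a bounded number of points left, and all but one of them have distance at least $\frac12$ from $x$. So $(P,c)$ is regular.

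Comparison with an integral gives $c+\sum_{\lambda\in P}(s+|\lambda|)^{-1}\asymp(1+s)^{-\beta}$ for $s\ge0$. We always have $|x-\lambda|\le|x|+|\lambda|$. We have $|x-\lambda|\asymp|x|+|\lambda|$ on any cone $\mathcal C$ which keeps a positive angle from the finitely many rays through $P$. Finally, $\int_{|x|\le R}|x-\lambda|^{-1}dx\le CR^3/(R+|\lambda|)$. These facts give (b).

By (b), the distance from the fibre over $0$ to a point over $x$ is at least $C^{-1}|x|^{1-\beta/2}$ if $|x|\ge1$, and at most $C|x|^{1-\beta/2}$ if also $x\in\mathcal C$. So the volume of a large ball of radius $r$ is comparable to $R^{3-\beta}$, where $R=r^{2/(2-\beta)}$. This equals $r^\alpha$.
\end{proof}

\subsection{Topology of torus fibrations}

By a \emph{flat} in $(\bR^3)^k$ we mean a set $\{\ell=\lambda\}$, where $\lambda\in\bR^3$ and $\ell$ is a non-zero linear combination of the $k$ projections to $\bR^3$. Rotations act diagonally on $(\bR^3)^k$.

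\begin{lemma}\label{le:topology}
Let a torus $T$ act on a manifold $N$. Let $N^\circ\subset N$ be an invariant open set whose complement is a locally finite union of submanifolds of codimension at least four. Suppose that $N^\circ$ is a principal $T$-bundle over the complement $B$ of an infinite, locally finite family of flats.
\begin{enumerate}
\item If $\pi_1(T)$ is generated by circles which have a fixed point in $N$, then $N$ is simply connected.
\item If a finite group $H\subset\SO(3)$ acts on $(N,N^\circ)$ and covers its action on $B$, then $H^2(N)^H$ is infinite-dimensional.
\end{enumerate}
\end{lemma}
\begin{proof}
By general position, $B$ is simply connected and the inclusion $N^\circ\subset N$ induces isomorphisms on $\pi_1$ and on $H^2$. So $\pi_1(N)$ is a quotient of $\pi_1(T)$. The orbits of a circle with a fixed point are null-homotopic in $N$, which proves (a).

For each flat, pull back the area class of $S^2$ by $(\ell-\lambda)/|\ell-\lambda|$. Evaluation on small linking spheres shows that these classes are linearly independent in $H^2(B)$. They are permuted by $H$, so the sums over the orbits span an infinite-dimensional subspace of $H^2(B)^H$. By the Leray--Serre spectral sequence, the kernel of $H^2(B)\to H^2(N^\circ)$ has dimension at most $\dim T$. This proves (b).
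\end{proof}

In particular, the lemma applies to $Y(P,c)$ when $P$ is infinite.

\section{Construction Results}

\subsection{Existence}\label{subsec:existence}

We begin with a statement about arbitrary eight-manifolds. The point is that its constants depend only on the local geometry.

\begin{proposition}\label{pro:existence}
For every $A\ge1$ there are $\epsilon,C>0$ with the following property. Let $\Phi$ be an $A$-bounded $\Spin(7)$-structure on a manifold $M$, and let $\Psi$ be a smooth closed four-form with $\|\Psi-\Phi\|\le\epsilon$. Then $M$ has a smooth torsion-free $\Spin(7)$-structure $\tilde\Phi$ with
\begin{equation*}
\|\tilde\Phi-\Phi\|\le C\,\|\Psi-\Phi\| .
\end{equation*}
Its metric is complete, and it is invariant under every diffeomorphism which preserves $\Phi$ and $\Psi$.
\end{proposition}
\begin{proof}
All metric notions refer to $\Phi$, and all constants depend only on $A$.

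\emph{Step I: An operator of order zero.}
Let $E$ be the $L^2$-closure of the space of differentials of compactly supported three-forms. By Stokes' theorem, $E$ is orthogonal to $\star E$. The orthogonal complement $\mathcal H$ of $E\oplus\star E$ is $\star$-invariant and consists of weakly closed forms. A self-dual $L^2$-form $f$ therefore decomposes uniquely as $f=h+b+\star b$ with $h\in\mathcal H$ and $b\in E$. Put $Sf=b-\star b$. Then $Sf$ is anti-self-dual, and since $f+Sf=h+2b$,
\begin{equation}\label{eq:S}
d(f+Sf)=0,\qquad \|Sf\|_{L^2}\le\|f\|_{L^2}.
\end{equation}

\emph{Step II: The H\"older estimate.}
An anti-self-dual four-form $u$ satisfies $dd^*u=-\star d^*du$, and so $\Delta u=2(d^*du)^-$. By \eqref{eq:S}, we have $\Delta Sf=-2(d^*df)^-$ in the sense of distributions. Let $B$ be one of the charts given by $A$-boundedness and $B'$ the ball of half the radius. The interior Schauder estimate gives
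\begin{equation*}
\|Sf\|_{C^{2,1/2}(B')}\le C\left(\|f\|_{C^{2,1/2}(B)}+\|Sf\|_{L^2(B)}\right).
\end{equation*}
The last term is at most $\|f\|_{L^2(M)}$. Taking the supremum over all charts, we obtain $\|Sf\|\le C\|f\|$.

\emph{Step III: The non-linear equation.}
The map $F$ of Lemma \ref{le:graph} is equivariant, so it can be applied pointwise on $M$. It vanishes to second order at $0$, and $\|\cdot\|$ dominates the supremum norm. So for small anti-self-dual forms $a,a'$,
\begin{equation*}
\|F(a)-F(a')\|\le C\left(\|a\|+\|a'\|\right)\|a-a'\| .
\end{equation*}
Put $e=\Psi-\Phi$. By Step II, $\|e^--Se^+\|\le C_0\|e\|$ for some constant $C_0$. For small $\epsilon$, the map
\begin{equation*}
a\longmapsto e^-+S\left(F(a)-e^+\right)
\end{equation*}
is thus a contraction of the ball $\{\|a\|\le2C_0\|e\|\}$. Let $a$ be its fixed point and put $\tilde\Phi=\Phi+a+F(a)$. This is a $\Spin(7)$-structure which satisfies the required estimate. With $f=F(a)-e^+$ we have $\tilde\Phi=\Psi+f+Sf$, so $\tilde\Phi$ is closed by \eqref{eq:S}.

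\emph{Step IV: The remaining properties.}
The form $a\in C^{2,1/2}$ solves $\Delta a+2(d^*dF(a))^-=-2(d^*d\Phi)^-$. For small $a$ this is a quasilinear elliptic system with smooth coefficients, so $a$ is smooth. The metric of $\tilde\Phi$ is bi-Lipschitz to that of $\Phi$ and hence complete. Finally, $a$ is the limit of the iterates of $0$, and each iterate is invariant under the common symmetries of $\Phi$ and $\Psi$.
\end{proof}

\begin{corollary}\label{co:G2}
For every $A\ge1$ there are $\epsilon,C>0$ with the following property. Let $\varphi$ be a closed, $A$-bounded $\G_2$-structure on a non-compact manifold $M$, and let $\psi$ be a smooth closed four-form with $\|\psi-\star\varphi\|\le\epsilon$. Then $M$ has a complete torsion-free $\G_2$-structure $\tilde\varphi$ with $\|\tilde\varphi-\varphi\|\le C\|\psi-\star\varphi\|$.
\end{corollary}
\begin{proof}
Apply Proposition \ref{pro:existence} to $\Phi=ds\wedge\varphi+\star\varphi$ and $\Psi=ds\wedge\varphi+\psi$ on $\bR/\bZ\times M$. The resulting metric $\tilde g$ is complete and Ricci-flat, and $\partial_s$ is a Killing field. So $\kappa=\tilde g(\partial_s,\cdot)$ satisfies $d^*d\kappa=0$. Moreover $\mu=\kappa-ds$ lies in $L^2$, because $\tilde\Phi-\Phi$ does. For a compactly supported function $\chi$, we pair $d^*d\mu=0$ with $\chi^2\mu$ and get
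\begin{equation*}
\|\chi\, d\mu\|_{L^2}\le2\sup|d\chi|\;\|\mu\|_{L^2}.
\end{equation*}
By completeness we may let $\chi\to1$ and $\sup|d\chi|\to0$. Hence $d\kappa=0$, and $\partial_s$ is parallel. Its length is one, since $|\partial_s|^2-1$ is a constant in $L^2$ and the volume is infinite. It follows that $\tilde\varphi=\partial_s\hook\tilde\Phi$ descends to a torsion-free $\G_2$-structure on $M$. The estimate, and with it completeness, follows from $\tilde\varphi-\varphi=\partial_s\hook(\tilde\Phi-\Phi)$.
\end{proof}

\subsection{Resolutions}\label{subsec:resolution}

In this subsection, $Z$ is a non-compact tame orbifold of one of the following two kinds.
\begin{itemize}
\item[(i)] $Z$ has a torsion-free $\G_2$-structure and its singular set is a circle. A neighbourhood of the circle is a product $S^1\times U/\bZ_3$, where $U$ is a Calabi--Yau threefold on which $\bZ_3$ acts with one fixed point, and by scalars on the tangent space there.
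\item[(ii)] $Z$ has a torsion-free $\Spin(7)$-structure and finitely many singular points. The tangent cone at each of them, with its four-form, is $\bC^4/\bZ_4$ or $V/Q$ as in Subsection \ref{subsec:models}. The second type occurs at least once.
\end{itemize}
Let $M$ be the manifold obtained by replacing neighbourhoods of the components of the singular set by $S^1\times X_3$, $X_4$ or $X_Q$, as appropriate.

\begin{lemma}\label{le:restop}
The group $\pi_1(M)$ is the quotient of $\pi_1(Z^{\reg})$ by the normal closure of the images of the local groups $\bZ_3$, $\bZ_4$ and $\langle I_1\rangle\subset Q$. If $H^2(Z^{\reg})$ is infinite-dimensional, then $b_2(M)=\infty$.
\end{lemma}
\begin{proof}
The fundamental group of the end of each model maps onto that of the model, with the stated group as its kernel. So the first claim is van Kampen's theorem. For the second, $Z^{\reg}$ is diffeomorphic to the complement of a compact submanifold of $M$, so $H^3(M,Z^{\reg})$ is finite-dimensional.
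\end{proof}

\begin{proposition}\label{pro:resolution}
The manifold $M$ has a complete torsion-free structure with bounded curvature, positive injectivity radius and the same volume growth as $Z$. If $M$ is simply connected, the structure can be chosen to have holonomy $\G_2$ in case \textup{(i)} and $\Spin(7)$ in case \textup{(ii)}.
\end{proposition}
\begin{proof}
In case (i), put $n=3$ and let $\sigma$ stand for each of $\varphi$ and $\star\varphi$. In case (ii), put $n=4$ and $\sigma=\Phi$.

\emph{Step I: Closed forms on $M$.}
Take normal coordinates at a singular point, or at the fixed point in $U$. Since $\sigma$ is parallel, $\sigma=\sigma_0+O(r^2)$. Radial integration gives an invariant primitive of $\sigma-\sigma_0$ which is $O(r^3)$. Now multiply all lengths in $Z$ by $t^{-1}$, where $t>0$ is small. In the dilated coordinates, the form on $Z$ is
\begin{equation*}
\sigma_0+d\zeta_t,\qquad |\nabla^k\zeta_t|\le C_k\,t^2r^{3-k}\quad\text{for }r\le C^{-1}t^{-1}.
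\end{equation*}
Put $R=t^{-1/(n+1)}$, so that $t^2R^2=R^{-2n}$. Let $\chi$ be a fixed smooth function of $r/R$ which is $0$ near $\{r\le R\}$ and $1$ near $\{r\ge2R\}$. We define a closed form $\sigma_t$ on $M$ to be the form of the model for $r\le R$, the form of the dilated orbifold outside $\{r\le2R\}$, and
\begin{equation*}
\sigma_t=\sigma_0+d\bigl((1-\chi)\eta+\chi\zeta_t\bigr)
\end{equation*}
on the neck $\{R\le r\le2R\}$. By \eqref{eq:ALE}, $\sigma_t-\sigma_0$ is $O(R^{-2n})$ in $C^4$ on the neck.

\emph{Step II: Perturbation.}
In case (i) we have obtained closed forms $\varphi_t$ and $\psi_t$. For small $t$, the first is a $\G_2$-structure, as this is an open condition. Put $e_t=\psi_t-\star\varphi_t$. In case (ii) we have obtained a closed form $\Psi_t$. Let $\Phi_t$ be $\Psi_t$ outside the necks, and the point of $\mathcal A$ nearest to $\Psi_t$ in the flat metric on the necks. This is a smooth $\Spin(7)$-structure. Put $e_t=\Psi_t-\Phi_t$.

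In both cases $e_t$ is supported in the necks and is $O(R^{-2n})$ in $C^4$. In case (i), the singular circle has length $O(t^{-1})=O(R^4)$, so the neck has volume $O(R^{10})$. In case (ii), the necks have volume $O(R^8)$. Hence
\begin{equation*}
\|e_t\|=O(R^{-1})\ \text{ in case (i)},\qquad \|e_t\|=O(R^{-4})\ \text{ in case (ii)}.
\end{equation*}
The structures $\varphi_t$ and $\Phi_t$ are $A$-bounded with $A$ independent of $t$. On the models this follows from \eqref{eq:ALE}, for $R\le r\le C^{-1}t^{-1}$ from Step I, and on the rest from the tameness of $Z$. So for small $t$, Corollary \ref{co:G2} and Proposition \ref{pro:existence} give complete torsion-free structures $\tilde\varphi_t$ and $\tilde\Phi_t$. Their $C^2$-distance from $\varphi_t$ and $\Phi_t$ tends to zero with $t$. They have bounded curvature and the volumes of their unit balls are bounded below, so their injectivity radius is positive. Outside a compact set they are bi-Lipschitz to $Z$, which gives the volume growth.

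\emph{Step III: Holonomy.}
Let $M$ be simply connected, and suppose that the holonomy is a proper subgroup for a sequence $t\to0$. By Lemma \ref{le:holonomy} there are parallel forms $\tau_t$ of length one. They have degree one in case (i), and degree one or two in case (ii).

In case (ii), the metrics converge in $C^2$ on compact subsets of $X_Q$ to the metric of $X_Q$. By the Arzel\`a--Ascoli theorem, a subsequence of the $\tau_t$ converges to a parallel form of length one on $X_Q$. This contradicts Lemma \ref{le:models}.

In case (i), fix $q\in X_3$ and consider the loop $S^1\times\{q\}$ in $M$. Around any sequence of points on this loop, the metrics converge in $C^2$ on compact sets to that of $\bR\times X_3$. By Lemma \ref{le:models}, every limit of the $\tau_t$ is $\pm d\vartheta$. So for small $t$, the function $\tau_t(\partial_\vartheta)$ has no zero on the loop. The closed form $\tau_t$ then has a non-zero period, which is impossible on a simply connected manifold.
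\end{proof}

\subsection{Holonomy $\G_2$}\label{subsec:G2}

Here we prove Theorem \ref{th:main} (a). Let $\Gamma$ be the group of motions of $\bR^3$ generated by the unit translations $\tau_1,\tau_2,\tau_3$ and by
\begin{equation*}
a(y)=(y^2,y^3,y^1),\qquad b(y)=\left(y^1+\tfrac12,\ \tfrac12-y^2,\ -y^3\right).
\end{equation*}
This is the space group $P2_13$. The conjugates $b'=a^{-1}ba$ and $b''=aba^{-1}$ are
\begin{equation*}
b'(y)=\left(-y^1,\ y^2+\tfrac12,\ \tfrac12-y^3\right),\qquad b''(y)=\left(\tfrac12-y^1,\ -y^2,\ y^3+\tfrac12\right),
\end{equation*}
and one checks that
\begin{equation}\label{eq:relations}
bb'=\tau_3^{-1}b'',\qquad b^2=\tau_1,\qquad b\tau_2b^{-1}=\tau_2^{-1}.
\end{equation}
So the linear part identifies $\Gamma/\bZ^3$ with the group $H\cong A_4$ of rotations of the tetrahedron
\begin{equation*}
P_0=\{(1,1,1),\ (1,-1,-1),\ (-1,1,-1),\ (-1,-1,1)\}.
\end{equation*}
In this way $H$ acts on $T^3=\bR^3/\bZ^3$. The three involutions $b,b',b''$ have no fixed points there. The fixed set of $a$ is the circle $\{y^1=y^2=y^3\}$.

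\begin{lemma}\label{le:normalclosure}
The normal closure of $a$ is $\Gamma$.
\end{lemma}
\begin{proof}
In the quotient we have $b=b'=b''$ and $\tau_1=\tau_2=\tau_3=:\tau$. The relations \eqref{eq:relations} give in turn $b=\tau^{-1}$, $\tau^3=1$ and $\tau^2=1$.
\end{proof}

Let $Y=Y(P,c)$ be given by Lemma \ref{le:growth} for $H$, $P_0$ and $\alpha=\nu$. Let $p$ be the nut over $(1,1,1)$. It is the only nut over the axis of $a$. Let $I$ be the complex structure on $Y$ which corresponds to this axis.

\begin{lemma}\label{le:lift}
The action of $H$ on $\bR^3$ by rotations lifts to $Y$ in such a way that $a$ fixes only the point $p$ and acts on $(T_pY,I)$ by a scalar.
\end{lemma}
\begin{proof}
The standard lift of $a$ is $I$-holomorphic and multiplies the holomorphic two-form by a primitive cube root of unity $\zeta$. It is the identity over the half-axis which starts at $(1,1,1)$ and contains $0$. So its eigenvalues at $p$ are $1$ and $\zeta$. The group $\U(1)$ acts on the two eigenlines with weights $\pm1$ and $\mp1$. Thus there is $z\in\U(1)$ of order three whose product with the standard lift acts on $T_pY$ as $\zeta^2$. Multiply the standard lifts by the character $H\to\U(1)$ that sends $a$ to $z$.

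Every fixed point of $a$ lies over its axis. Over each of the two open half-axes starting at $(1,1,1)$, the map $a$ is a constant element of $\U(1)$. Neither element is trivial, because $p$ is an isolated fixed point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main} (a)]
The product $Y\times T^3$ carries the torsion-free $\G_2$-structure
\begin{equation*}
\varphi=dy^1\wedge dy^2\wedge dy^3-\sum_{m=1}^3dy^m\wedge\omega_m ,
\end{equation*}
which is invariant under the diagonal action of $H$. Put $Z=(Y\times T^3)/H$. By Lemmas \ref{le:GHtame} and \ref{le:growth}, $Z$ is tame and has volume growth $r^\nu$.

Only the elements of order three have fixed points. These form four disjoint circles, one over each point of $P_0$, which $H$ permutes transitively. Near the circle fixed by $a$, the $\G_2$-manifold $Y\times T^3$ is the product of that circle and a neighbourhood $U$ of $(p,0)$ in the Calabi--Yau threefold $Y\times\bC$. The differential of $a$ at $(p,0)$ lies in $\SU(3)$. By Lemma \ref{le:lift}, two of its eigenvalues are the same primitive cube root of unity, so the third is as well. Hence $Z$ is of kind (i). Let $M$ be its resolution.

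By Lemma \ref{le:topology}, $Y$ is simply connected. We have $Z=(Y\times\bR^3)/\Gamma$, and the points with non-trivial stabiliser have codimension six. So $\pi_1(Z^{\reg})=\Gamma$, and $M$ is simply connected by Lemmas \ref{le:restop} and \ref{le:normalclosure}. Also $H^2(Z^{\reg})=H^2(Y\times T^3)^H$ contains $H^2(Y)^H$. So $b_2(M)=\infty$ by Lemmas \ref{le:topology} and \ref{le:restop}. Proposition \ref{pro:resolution} gives the metric.
\end{proof}

\subsection{Holonomy $\Spin(7)$}\label{subsec:Spin7}

Here we prove Theorem \ref{th:main} (b). Let $R_m$ be the rotation by $\pi$ about the $m$-th coordinate axis, and let $D=\{1,R_1,R_2,R_3\}$. Write $\nu=\kappa+\alpha$ with $\kappa\in\{3,4\}$ and $\alpha\in[3,4)$. We use three spaces $Y_j=Y(P_j,c_j)$, with potentials $V_j$, moment maps $x_j$ and Killing fields $\xi_j$:
\begin{itemize}
\item $P_1=\{0\}$ and $c_1=4-\kappa$, so that $Y_1$ is Euclidean space or Taub--NUT space;
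\item $P_2=\{0,e_3,-e_3\}$ and $c_2=0$, where $e_3=(0,0,1)$;
\item $(P_3,c_3)$ is given by Lemma \ref{le:growth} for the group $D$, the empty set and $\alpha$.
\end{itemize}
All three pairs are regular. Let $K\subset\U(1)^3$ be the circle $\{(z,z,z^{-2})\}$. We consider the hyperk\"ahler quotient \cite{HKLR}
\begin{equation*}
W=L/K,\qquad L=\{x_1+x_2=2x_3\}\subset Y_1\times Y_2\times Y_3 .
\end{equation*}
A point $(p_1,p_2,p_3)\in L$ has trivial stabiliser in $K$ unless $p_1$ and $p_2$ are both nuts. In that case $|x_3|\le\frac12$, so $p_3$ is not a nut and the stabiliser is $\{z=\pm1\}$. Thus $W$ is a hyperk\"ahler orbifold of dimension eight with exactly three singular points $o,o_+,o_-$. They are given by $x_1=0$ and $x_2=0,e_3,-e_3$. At such a point the $K$-orbit lies in the third factor, so the tangent cone of $W$ is $(T_{p_1}Y_1\oplus T_{p_2}Y_2)/\pm1$ with the product hyperk\"ahler structure.

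\begin{lemma}\label{le:Wtame}
The orbifold $W$ is tame.
\end{lemma}
\begin{proof}
The submanifold $L$ is closed in a complete manifold, so $L$ and $W$ are complete. The generator of $K$ is $\xi=\xi_1+\xi_2-2\xi_3$. At each point of $L$, some $x_j$ has distance at least $\frac12$ from $P_j$. Otherwise we would have $|x_1|<\frac12$, $|x_2|<\frac32$ and $|x_3|>\frac32$, which is impossible on $L$. For that $j$, regularity gives $V_j\le C$. Hence $|\xi|\ge C^{-1}$ on $L$.

The components of the moment map have the orthogonal gradients $I_m\xi$ and the Hessians $I_m\nabla\xi$. So the second fundamental form of $L$ is bounded by $C|\nabla\xi|/|\xi|$, and the same is true of the O'Neill tensor of $L\to W$. By Lemma \ref{le:GHtame} (a) and the formulas of Gauss and O'Neill, $W$ has bounded curvature.

Since its second fundamental form is bounded, $L$ is locally a graph of uniform size in the uniform charts of the product. So for fixed $r\le r_0$, the volume of an $r$-ball $B$ in $L$ has a positive lower bound. Given a $K$-orbit, choose $j$ such that $|\xi_j|$ is largest along it. The orbit has speed at most $\sqrt6\,|\xi_j|$. By Lemma \ref{le:GHtame} (b), it spends time at most $1/|\xi_j|$ in $B$. So it meets $B$ in a set of length at most $\sqrt6$. By the coarea formula, the image of $B$ in $W$ has volume at least $\vol(B)/\sqrt6$.
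\end{proof}

\begin{lemma}\label{le:Wgrowth}
The orbifold $W$ has volume growth $r^\nu$.
\end{lemma}
\begin{proof}
The torus $T=\U(1)^3/K$ acts on $W$ with quotient map $(x_1,x_3)\colon W\to(\bR^3)^2$. Put $x_2=2x_3-x_1$. Away from the flats $\{x_j=\lambda\}$, $\lambda\in P_j$, this is a principal bundle and a Riemannian submersion onto the metric $\sum_jV_j|dx_j|^2$. In the coordinates $(x_1,x_3)$, this metric is the tensor product of the Euclidean metric with
\begin{equation*}
\mathcal U=\begin{pmatrix}V_1+V_2&-2V_2\\-2V_2&4V_2+V_3\end{pmatrix},\qquad \det\mathcal U=V_1V_3+V_2V_3+4V_1V_2 .
\end{equation*}
Since $(x_1,x_3)$ is a hyperk\"ahler moment map, the corresponding Killing fields have Gram matrix $\mathcal U^{-1}$. So the volume measure of $W$ projects to a constant multiple of $\det\mathcal U\,dx_1dx_3$.

Let $\beta$ and $\mathcal C$ be as in Lemma \ref{le:growth}, and let $r$ be large. Put $s_1=r^{\kappa-2}$ and $s_3=r^{2/(2-\beta)}$. Both are at most $r^2$, and
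\begin{equation}\label{eq:integrals}
\int_{|x_1|\le s_1}V_1\,dx_1\asymp r^\kappa,\qquad
\int_{|x_3|\le s_3}V_3\,dx_3\asymp\int_{x_3\in\mathcal C,\,|x_3|\le s_3}V_3\,dx_3\asymp r^\alpha .
\end{equation}
By the lower bounds on $V_1$ and $V_3$, the ball $B(o,r)$ lies over $\{|x_1|\le Cs_1,\ |x_3|\le Cs_3\}$. The integral of $V_2$ over any ball of radius $s$ in $\bR^3$ is at most $Cs^2$. We have $s_1^2\le r^\kappa$ and $s_3^2\le s_3^{3-\beta}=r^\alpha$. So each of the three terms of $\det\mathcal U$ contributes at most $Cr^{\kappa+\alpha}$ to the volume of $B(o,r)$.

Conversely, let $|x_1|\le s_1$, $|x_3|\le s_3$ and $x_3\in\mathcal C$. The segment from $(x_1,x_3)$ to $0$ has length at most
\begin{equation*}
C\left(c_1|x_1|+|x_1|^{1/2}+|x_2|^{1/2}+|x_3|^{1-\beta/2}\right)\le Cr .
\end{equation*}
For almost all such points the segment meets the flats only at $0$. Its horizontal lifts end at $o$, the only point over $0$. So $B(o,Cr)$ contains the fibres over these points. By \eqref{eq:integrals} and $\det\mathcal U\ge V_1V_3$, its volume is at least $C^{-1}r^{\kappa+\alpha}$.
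\end{proof}

We now let $D$ act on $W$. For $j=1,2$, any lift of $R_m$ to $Y_j$ fixes the nut over $0$. Its differential there, composed with $I_m^{-1}$, preserves all three K\"ahler forms and commutes with $\U(1)$. So it belongs to $\U(1)$. Hence there is a unique lift whose differential at this nut is $I_m$. As an isometry is determined by its differential at one point, these lifts generate an action of $Q$ on $Y_j$, in which $-1$ acts as $-1\in\U(1)$.

On $Y_3$ we let $Q$ act through $Q/\pm1=D$ by the standard lifts. The set $P_3$ misses the coordinate axes, so the lift of $R_m$ is the identity over the whole $m$-th axis. The diagonal action of $Q$ preserves $L$ and commutes with $K$, and $-1\in Q$ acts as $(-1,-1,1)\in K$. We obtain an action of $D$ on $W$. It changes the K\"ahler forms only by signs, so it preserves the torsion-free $\Spin(7)$-structure \eqref{eq:hk}. Put $Z=W/D$.

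\begin{lemma}\label{le:singular}
The group $D$ acts freely on $W^{\reg}$, and $Z$ has two singular points. One has tangent cone $V/Q$, and its local group maps to $D$ by $I_m\mapsto R_m$. The other has tangent cone $\bC^4/\bZ_4$, and its local group maps onto $\langle R_3\rangle$.
\end{lemma}
\begin{proof}
Suppose that $R_m$ fixes the class of $(p_1,p_2,p_3)\in L$. Then $x_3$ lies on the $m$-th axis, so $p_3$ is not a nut and is fixed by $I_m\in Q$. The element of $K$ which moves $(p_1,p_2,p_3)$ in the same way as $I_m$ therefore has $z=\pm1$. So $I_m^2=-1$ fixes $p_1$ and $p_2$, and both are nuts. This proves the first claim.

The point $o$ is fixed by $D$. By construction, $Q$ fixes each point of $L$ over $o$ and acts on $T_{p_1}Y_1\oplus T_{p_2}Y_2$ by the complex structures. This gives the first singular point.

The points $o_\pm$ are exchanged by $R_1$ and $R_2$, and $I_3\in Q$ fixes each point of $L$ over $o_+$. It acts on $T_{p_1}Y_1$ as the complex structure $I_3'$. To find its action on $T_{p_2}Y_2$, consider the two-sphere in $Y_2$ over the segment from $0$ to $e_3$. This sphere is holomorphic for the third complex structure, and our map rotates it. The eigenvalue at the pole over $0$ is $i$, so the eigenvalue at the pole $p_2$ is $-i$. The map reverses the holomorphic two-form $\omega_1+i\omega_2$, so its determinant is $-1$ and the second eigenvalue at $p_2$ is also $-i$. The local group is thus generated by the complex structure $(I_3',-I_3'')$. By Lemma \ref{le:twoSU4}, the tangent cone is $\bC^4/\bZ_4$ with its standard four-form.
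\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main} (b)]
By Lemmas \ref{le:Wtame}, \ref{le:Wgrowth} and \ref{le:singular}, $Z$ is an orbifold of kind (ii) with volume growth $r^\nu$. Let $M$ be its resolution.

We apply Lemma \ref{le:topology} to the action of $T=\U(1)^3/K$ on $W^{\reg}$ and to the flats $\{x_j=\lambda\}$, $\lambda\in P_j$. The preimage of each flat has codimension four. Since $K$ is connected, the three factors of $\U(1)^3$ generate $\pi_1(T)$. The $j$-th factor fixes the points of $W^{\reg}$ at which $p_j$ is a nut, and such points exist for every $j$. So $W^{\reg}$ is simply connected and $H^2(W^{\reg})^D=H^2(Z^{\reg})$ is infinite-dimensional.

It follows that $\pi_1(Z^{\reg})=D$. By Lemmas \ref{le:restop} and \ref{le:singular}, the resolution of the first singular point kills $R_1$ and that of the second kills $R_3$. So $M$ is simply connected, and $b_2(M)=\infty$ by Lemma \ref{le:restop}. Proposition \ref{pro:resolution} gives the metric.
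\end{proof}

\begin{remark}
The ranges of $\nu$ in Theorem \ref{th:main} come from the four-dimensional building blocks, and we do not claim that they are optimal. In particular, we do not know whether a complete manifold with holonomy $\G_2$ or $\Spin(7)$ and Euclidean volume growth must have finite topological type.
\end{remark}

\section*{Appendix}

Table \ref{table} lists the orbifolds used in the proof of Theorem \ref{th:main}. The number $\alpha\in[3,4)$ is the order of volume growth of the factor of infinite type, which is $Y$ in the first row and $Y_3$ in the other two.

\begin{table}[ht]
\centering
\caption{The orbifolds and their resolutions}\label{table}
\renewcommand{\arraystretch}{1.4}
\small
\begin{tabular}{llllc}
\hline
holonomy & orbifold & singularities & models & $\nu$\\
\hline
$\G_2$ & $(Y\times T^3)/A_4$ & $S^1\times\bC^3/\bZ_3$ & $S^1\times X_3$ & $\alpha$\\
$\Spin(7)$ & $W/D$, $Y_1$ Taub--NUT & $V/Q$, $\bC^4/\bZ_4$ & $X_Q$, $X_4$ & $\alpha+3$\\
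$\Spin(7)$ & $W/D$, $Y_1=\bR^4$ & $V/Q$, $\bC^4/\bZ_4$ & $X_Q$, $X_4$ & $\alpha+4$\\
\hline
\end{tabular}
\end{table}

\end{document}
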